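# Polynomial bounds in the uniform dynamical Manin–Mumford theorem for $(\mathbb P^1)^n$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Phi=(f_1,\dots,f_n)$ act on $(\mathbb P^1)^n$, where $f_i$ is a rational map of degree $d_i$ and $2\le d_i\le d$. For $n=2$ we write $\Phi=(f,g)$. A map is *exceptional* if it is conjugate to a power, ±Chebyshev or Lattès map. The degree of a closed set is the sum of the Segre degrees of its components.

**Previous results.** Suppose the $d_i$ are equal and at most one $f_i$ is exceptional. Ji and Yap [JY, Thm 1.4] bounded the number of components of $\overline{V\cap\operatorname{Prep}(\Phi)}$ in terms of $(n,d,\deg V)$. They also proved a height gap with a constant $c(n,d,\deg V)$ [JY, Thm 1.5]. DeMarco and Mavraki [DM, Thm 1.6] bounded the degree of this set without either hypothesis on $\Phi$.

Both proofs fix $\deg V$, and neither controls the growth of the bound with $\deg V$. To my knowledge, polynomial bounds were known only for maps coming from algebraic groups (see [DP1, DP2]), even for a single fixed $\Phi$. We prove a bound that is both uniform and polynomial.

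**Theorem A.** *There is $A=A(n,d)$ such that for every $\Phi$ over $\mathbb C$ and every irreducible $V\subset(\mathbb P^1)^n$ of degree $D$,*
$$\deg\overline{V\cap\operatorname{Prep}(\Phi)}\le(2D)^A .$$

An irreducible hypersurface $V=\{P=0\}$, with $n\ge2$, is *essential* if all partial degrees $\delta_i=\deg_{x_i}P$ are positive. An exceptional $f_i$ comes from a quotient map $\varpi_i:G_i\to\mathbb P^1$, where $G_i$ is $\mathbb G_m$ or an elliptic curve. We call an essential $V$ *weakly special* in the following two cases.

- $n=2$ and $V$ has a *relation*: $(f^a,g^b)(V)=(f^{a'},g^{b'})(V)$ with $0\le a<a'$ and $0\le b<b'$. Its *length* is $\max(a',b')$.
- All $f_i$ are exceptional and $V$ is a *coset*: the closure of the image of a translate of a connected subgroup of $\prod G_i$.

Over $\overline{\mathbb Q}$, let $\overline{\mathcal L}_i$ be the canonical adelic line bundle of $f_i$, and $\hat h_i$ its height. For an effective divisor $V$ put
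$$m(V)=\overline{\mathcal L}_1\cdots\overline{\mathcal L}_n\cdot V\ \ge 0 .$$
This is the adelic form of the dynamical Mahler measure [CLM]. For equal degrees it is $\hat h_\Phi(V)\deg V/n!$ in the notation of [JY]. Let $h(f_i)$ be the infimum of the Weil heights of the conjugates of $f_i$, and put $h(\Phi)=\max(1,h(f_1),\dots,h(f_n))$.

**Theorem B.** *Let $\Phi$ and $V$ be defined over $\overline{\mathbb Q}$, with $V$ essential, not weakly special, and of partial degrees at most $D$.*

1. *For some $A=A(n,d)$ we have $m(V)\ge h(\Phi)(2D)^{-A}$. The points of $V$ with $\sum\hat h_i(x_i)\le h(\Phi)(2D)^{-A}$ lie in a divisor of degree at most $(2D)^A$ not containing $V$.*
2. *If some $f_i$ is non-exceptional and $h(\Phi)\le h_0$, then $m(V)\ge c(n,d,h_0)>0$, independently of $D$.*

Part 2 is a Lehmer-type inequality. It yields a nearly sharp count.

**Theorem C.** *Let $f,g$ be defined over $\mathbb C$ and not both exceptional. An essential curve that is not weakly special contains at most $C(f,g)\,\delta_1\delta_2\log^2(2\delta_1\delta_2)$ preperiodic points.*

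This is optimal up to the logarithm. Take a very general $(1,1)$-curve through a preperiodic point over which $(f^a,g^b)$ is unramified. Its preimage is irreducible by Bertini's theorem and has exactly $\delta_1\delta_2$ preperiodic points.

**Theorem D.** *If $f,g$ over $\mathbb C$ are not both exceptional, the period of a periodic essential curve is bounded in terms of $d$ alone.*

This was known for polynomials [GN]. For rational maps the known bounds depend on the degree of the curve [DM, Thm 1.2] or on the pair $(f,g)$ [Pa]. Pakovich [Pa] notes that a bound in terms of $d$ was not known.

The constants are ineffective, because §5 uses compactness.

**Method.** As in [JX, JY], we push a curve of small height forward until its branches become approximate local symmetries of the equilibrium measures. The main new point is that these branches fall into a bounded number of very tight clusters, whatever the degree of the curve. The product formula then forces two images of the curve to coincide. We do not use the theorems of [JY] or [DM].

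## 2. Preliminaries

The letters $C,c$ denote positive constants depending only on $(n,d)$, unless stated otherwise. Put $L=\log 2D$. Until the transfer to $\mathbb C$ in §8 we work over a number field, which we enlarge freely. The symbol $\sum_v$ denotes the sum over its places with the usual normalized local degrees.

### Local estimates

Conjugate each $f_i$ so that its height is at most $h(f_i)+1$, and choose a homogeneous lift $F_i$ of resultant $1$. Put $\lambda=\lambda_v=\sum_i\log^+\|F_i\|_v$, increased by $10$ if $v\mid\infty$. Set
$$q=e^{-\lambda},\qquad H=\sum_v\lambda_v\asymp h(\Phi).$$
The *weight* of a set of places is the sum of $\lambda_v$ over it. Powers of $q$ absorb all archimedean constants. For instance, $|x+y|\le q^{-1}\max(|x|,|y|)$ at every place.

Write $[x,y]\le1$ for the chordal distance and $u^\#$ for the spherical derivative. An isometry taking $x$ to $0$ gives a *standard coordinate* $t$ at $x$, and we put $B(x,r)=\{|t|<r\}$ for $r\le1$. At finite places, discs and curves are Berkovich spaces.

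Let $f$ be one of the $f_i$, and let $\mu=\mu_f$ be its equilibrium measure at $v$. The canonical metric is the standard one multiplied by $e^{-\gamma}$, where
$$\gamma=\sum_{j\ge0}d_i^{-j-1}u\circ f^j,\qquad u(x)=\log\big(\|F_i(x)\|/\|x\|^{d_i}\big).$$
By the usual resultant estimates, $f$ is $q^{-C}$-Lipschitz and $|u|\le C\lambda$. Moreover $u$ is $q^{-C}$-Lipschitz if $v\mid\infty$, and is constant on discs of radius $q^C$ otherwise. Splitting the series at $j\approx s/C$ gives
$$|\gamma|\le C\lambda,\qquad \operatorname{osc}_{B(x,q^s)}\gamma\le C\lambda e^{-s/C}.\tag{2.1}$$

**Lemma 1.** *Let $\lambda>0$ and let $\sigma:B(x,r)\to\mathbb P^1$ be analytic.*

(a) *If the image of $\sigma$ lies in $B(y,q^s)$, then $\sigma^*\mu(B(x,qr))\le Ce^{-s/C}$. In particular $\mu(B(y,q^s))\le Ce^{-s/C}$.*

(b) *If $\sigma^*\mu(B(x,r))\le1/2$, then $\sigma^\#\le q^{-C}/r$ on $B(x,qr)$.*

*Proof.* (a) By Jensen's formula, $\lambda\,\sigma^*\mu(B(x,qr))$ is at most the oscillation of a potential of $\sigma^*\mu$ on $B(x,r)$. Use the potential $\gamma+\log\|(1,t)\|$ of $\mu$ and (2.1).

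(b) The image of the closed disc of radius $q^{1/2}r$ is compact and has measure at most $1/2$. By (a), its complement contains three classical points at mutual distance at least $q^C$. A $q^{-C}$-bi-Lipschitz Möbius map sends them to $0,1,\infty$. Conclude by Montel's theorem if $v\mid\infty$. Otherwise use that a nowhere vanishing function $F$ on a disc of radius $r'$ satisfies $|F'|\le|F|/r'$. ∎

### Heights

The bundles $\overline{\mathcal L}_i$ are nef and $\overline{\mathcal L}_i^2=0$ [Zh]. For a section $s$ of $\overline{\mathcal M}$ that is nonzero on a $k$-dimensional variety $Z$, we have [CT]
$$\overline{\mathcal M}\,\overline{\mathcal L}_1\cdots\overline{\mathcal L}_k\cdot Z=\overline{\mathcal L}_1\cdots\overline{\mathcal L}_k\cdot\operatorname{div}s-\sum_v\int_Z\log\|s\|_v\,c_1(\overline{\mathcal L}_1)\cdots c_1(\overline{\mathcal L}_k).\tag{2.2}$$
So a multihomogeneous form $Q$ with canonical sup norms $\|Q\|_v$ satisfies
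$$m(\operatorname{div}Q)\le\sum_v\log\|Q\|_v.\tag{2.3}$$

On a smooth curve, the pairing on integrable adelic bundles of degree zero is negative semidefinite [YZ]. Let $\overline{\mathcal M}$ have degree zero. Take finitely many functions $\varphi_v$, Lipschitz at infinite places and piecewise linear on a skeleton at finite places. Enlarge the field so that they are defined over its completions. With $\mathcal E(\varphi)=-\int\varphi\,dd^c\varphi$, Cauchy–Schwarz gives
$$\Big(\sum_v\int\varphi_v\,c_1(\overline{\mathcal M})\Big)^2\le-\overline{\mathcal M}^2\sum_v\mathcal E(\varphi_v).\tag{2.4}$$

**Lemma 2.** *Let $W$ be an effective divisor and $\varepsilon>0$. For infinitely many $f_n$-preperiodic $w$, the slice $W_w=W\cap\{x_n=w\}\subset(\mathbb P^1)^{n-1}$ satisfies $m(W_w)\le m(W)+\varepsilon$.*

*Proof.* Discard the components that are fibres of $x_n$. Fix a preperiodic $w_0$ with infinite backward orbit. Apply (2.2) to the section $F_n^k(x_n)\wedge w_0$, whose sup norms do not depend on $k$. This gives
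$$\sum_{f_n^k(w)=w_0}m(W_w)\le d_n^k\,m(W)+O(1).$$
All terms are nonnegative, and any fixed finite set accounts for $o(d_n^k)$ of them. ∎

## 3. Auxiliary polynomials

The next lemma is a quantitative Zhang inequality in the spirit of [DP1, MY]. The basis in its proof follows an idea of Looper [Lo].

**Lemma 3.** *Let $V=\{P=0\}$ be essential with $\delta_i\le D$, and let $K>T\ge1$ be integers. Let $S\subset V\cap\mathbb A^n$ consist of points with $\sum\delta_i\hat h_i(x_i)\le\varepsilon$. Suppose that $P$ divides every polynomial of partial degrees $<K\delta_i$ that vanishes on $S$. Then there is a nonzero form $Q$ of multidegree $(K\delta_i-1)_i$, divisible by $P^T$, with*
$$\sum_v\log\|Q\|_v\le\big((1-T/K)^{-n}-1\big)\big(CTH\log KD+K\varepsilon\big)+CH\log KD .$$
*In particular, if the hypothesis holds with $K=T^2\ge4$, then*
$$m(V)\le C\big(HT^{-1}\log TD+\varepsilon\big).\tag{3.1}$$

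*Proof.* The two components of $F_i$ generate an ideal containing all binary forms of degree at least $2d_i-1$. So every form of degree $k$ is a combination of forms $M\cdot(R\circ F_i)$, where $M$ is a monomial of degree at most $2d$ and $\deg R\le k/2$. Composition with $F_i$ preserves canonical sup norms. By induction, our space of forms has a basis $(e_j)$ with $\|e_j\|_v\le q^{-C\log KD}$.

This space has dimension $K^n\prod\delta_i$. The multiples of $P^T$ form a subspace of dimension $(K-T)^n\prod\delta_i$. By hypothesis, it is cut out by the equations $\partial_n^lQ(x)/l!=0$ for $x\in S$ and $l<T$.

By (2.1), the metric on our line bundle varies by a factor at most $q^{-C}$ on discs of radius $q^{C\log KD}$. Cauchy's estimate on these discs shows that each equation, in the basis $(e_j)$, has height at most $CTH\log KD+K\varepsilon$.

The absolute Siegel lemma [DP1, Lemme 4.7] says that $r<N$ equations of height at most $h$ in $N$ unknowns have a nonzero algebraic solution of height at most $\frac r{N-r}(h+\log N)+\log N+1$. This gives $Q$. Finally, (3.1) follows from $Tm(V)\le m(\operatorname{div}Q)$ and (2.3). ∎

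From here through §7, $n=2$ and $V$ is an essential curve with $\delta_i\le D$. Let $X$ be its normalization. The projections $\pi_1,\pi_2$ of $X$ have degrees $\delta_2,\delta_1$. Put $\nu_v=\pi_1^*\mu_f/\delta_2$.

The following Eisenstein-type estimate will control wild ramification.

**Lemma 4.** *Suppose $m(V)\le H$. There are functions $\ell_v\ge0$ on $X$ with $\sum_v\int\ell_v\,d\nu_v\le CHL$ and the following property. For each classical $z$ with $\ell_v(z)<\infty$, the map $\pi_1$ has an inverse branch through $z$ on $B(\pi_1z,e^{-\ell_v(z)})$.*

*Proof.* By Lemma 2 there are infinitely many $(x,y)\in V$ with $x$ preperiodic and $\delta_2\hat h_2(y)\le2H$. Lemma 3 with $K=2$, $T=1$ gives a multiple $Q$ of $P$ with $\sum_v\log\|Q\|_v\le CHL$. For degree reasons $P^2\nmid Q$.

The differential of $Q$ in the $y$-direction is therefore a nonzero section $\partial Q$ of $\mathcal O(2\delta_1-1,2\delta_2-3)$ on $X$. By (2.2),
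$$\sum_v\int\log\|\partial Q\|_v\,d\nu_v\ge-2m(V).$$
Put $\ell_v(z)=2\log(\|Q\|_v/\|\partial Q(z)\|_v)+C\lambda L$ with $C$ large. Work in standard coordinates on a bidisc of radius $q^{C'L}$ on which the metric varies by a factor at most $q^{-C'}$. There Cauchy's estimate gives $\ell_v\ge0$, and the implicit function theorem gives the branch. ∎

## 4. A criterion for a relation

Let $\lambda>0$, and let $t$ be a coordinate on an analytically embedded disc $\{|t|<r\}$ with $r>1$. A *tent* is the function $\varphi=\min(1,\lambda^{-1}\log^+|1/t|)$, extended by zero. Injective analytic maps carry tents to tents, and $\mathcal E(\lambda\varphi)=\lambda$.

Let $\rho\in[\frac1{4d},\frac14]$ and $0<\eta\le\frac14$. A *$(\rho,\eta)$-symmetry* on $B=B(x_0,r)$ is an analytic map $\sigma:B\to\mathbb P^1$ such that
$$\Big|\int\varphi\,d(\sigma^*\mu_g-\rho\mu_f)\Big|\le\eta\quad\text{for every tent }\varphi\text{ in }B .$$
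Then $\sigma^*\mu_g(B(x_0,q^2r))\le1/2$, so Lemma 1(b) gives
$$\sigma^\#\le q^{-C}/r\quad\text{on }B(x_0,q^3r).\tag{4.1}$$

Put $\phi_a=f^a\circ\pi_1$ and $e_a=\deg\phi_a$.

**Proposition 5.** *Given $\kappa>0$ and $M\ge1$ there is $T$, and given also $\eta>0$ there are $\varepsilon>0$ and $J$, with the following property. Let $d_1^{a_0}\ge4\delta_1$. Suppose that at each place in a set of weight at least $\kappa H$ there are discs $B'\subset B$ such that:*

(a) *$\mu_f(B')\ge\kappa$;*

(b) *for all $a\ge a_0$, the map $\phi_a$ has at least $\kappa e_a$ inverse branches on $B$;*

(c) *for each $\rho$, the $(\rho,\eta)$-symmetries on $B$ fall into at most $M$ classes, and $[\sigma_1,\sigma_2]\le q^T$ on $B'$ for any $\sigma_1,\sigma_2$ in the same class.*

*If $d_1^{a_0}m(V)\le\varepsilon\delta_1H$, then $V$ has a relation with $a_0\le a<a'\le a_0+J$, of length at most $C(a_0+J+L)$.*

*Proof.* For $a\ge a_0$, choose $b=b(a)\ge0$ maximal such that $\psi_a=g^b\circ\pi_2$ satisfies $\rho_a:=\deg\psi_a/e_a\le1/4$. Then $\rho_a\ge1/(4d)$ and $b\le C(a+L)$. For suitable $J=J(M,\eta)$, there are $M+1$ indices $a\in[a_0,a_0+J]$ whose $\rho_a$ lie within $\eta/2$ of a common $\rho$. We use only these indices. For each of them,
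$$m_a:=\phi_a^*\overline{\mathcal L}_1\cdot\psi_a^*\overline{\mathcal L}_2=\rho_ae_ad_1^am(V)/\delta_1\le e_ad^J\varepsilon H .$$

Let $k_v$ be the number of inverse branches $\iota$ of $\phi_a$ on $B$ for which $\psi_a\circ\iota$ is not a $(\rho_a,\eta/2)$-symmetry. For each such branch, transport a tent witnessing this to $X$. These tents have disjoint supports. Let $\varphi_v$ be $\lambda$ times their sum, with suitable signs.

Apply (2.4) to the degree zero bundle $\psi_a^*\overline{\mathcal L}_2-\rho_a\phi_a^*\overline{\mathcal L}_1$, whose square is $-2\rho_am_a$. We get
$$(\eta/2)^2\sum_v\lambda_vk_v\le e_ad^J\varepsilon H .$$
If $\varepsilon$ is small, there remains a set of places of weight at least $\kappa H/2$ on which $k_v\le\kappa e_a/2$ for all $M+1$ indices.

At such a place, each index $a$ has a class containing $\psi_a\circ\iota$ for at least $\kappa e_a/(2M)$ branches $\iota$. Two indices share this class. Hence one pair $a<a'$ does so on a set of places of weight at least $\kappa H/(2(M+1)^2)$.

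Suppose the curves $(\phi_a,\psi_a)(X)$ and $(\phi_{a'},\psi_{a'})(X)$ are different. Let $Y$ be the normalization of $\{(z,z'):\phi_a(z)=\phi_{a'}(z')\}$. It carries the map $x=\phi_a(z)$, of degree $e_ae_{a'}$. The section $\psi_a(z)\wedge\psi_{a'}(z')$ vanishes on no component of $Y$. By (2.1) and (2.2),
$$\frac1{e_ae_{a'}}\sum_v\int_Y-\log[\psi_a,\psi_{a'}]\;x^*\mu_f\le\frac{m_a}{e_a}+\frac{m_{a'}}{e_{a'}}+CH\le CH,$$
provided $d^J\varepsilon\le1$. The integrand is nonnegative. By (a) and (c), the left side is at least
$$\frac{\kappa H}{2(M+1)^2}\Big(\frac\kappa{2M}\Big)^2\kappa T .$$
This is a contradiction for large $T=T(\kappa,M)$. So the two curves coincide. Then $\rho_a=\rho_{a'}$, which gives $b(a)<b(a')$. ∎

## 5. Maps of bounded height

**Proposition 6.** *Let $f$ be non-exceptional and $H\le H_0$. There are $c,C$ depending on $(d,H_0)$ such that if $m(V)\le c$, then $V$ has a relation of length at most $CL$ with $a'-a\le C$.*

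We use Levin's theorem [Le] in the following form. Let $f$ be non-exceptional and let $U$ be a disc meeting its Julia set. Suppose that injective holomorphic maps $\tau_k$ on $U$ satisfy $\tau_k^*\mu_f=\mu_f$ and converge locally uniformly to an injective map. Then only finitely many $\tau_k$ are distinct.

*Proof.* Constants may depend on $H_0$. We check the hypotheses of Proposition 5 at archimedean places.

The exceptional maps of degree $d_1$ form a Zariski closed set defined over $\mathbb Q$: it consists of finitely many conjugacy classes and the flexible Lattès locus. One of its finitely many equations takes a nonzero value of bounded height at $F_1$. So at archimedean places of weight at least $cH$, the pair $(f,g)$ lies in a fixed compact set of pairs with $f$ non-exceptional. On this set $q\ge q_0>0$.

Cover the compact set by finitely many small compact pieces. On each piece we can fix a disc $B=B(x_0,r)$ that contains no critical value of $f^4$, such that $\mu_f(B')\ge c$ for $B'=B(x_0,q_0^4r)$. This is (a).

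*Hypothesis (b).* We count branches as in Lyubich's construction of $\mu_f$. Let $a_0\ge4$ be minimal with $d_1^{a_0}\ge16\delta_1$, and let $a\ge a_0$. The critical points of $\phi_a$ over $B$ are critical points of $\phi_{a-4}$. Since $X$ has genus at most $\delta_1\delta_2$, Riemann–Hurwitz bounds their number, with multiplicity, by $2\delta_1\delta_2+2e_{a-4}\le e_a/4$. A component of $\phi_a^{-1}(B)$ of degree $k\ge2$ contains at least $k-1\ge k/2$ of them. So at least $e_a/2$ components have degree one.

*Hypothesis (c).* By (4.1), the symmetries are uniformly equicontinuous on $B''=B(x_0,q_0^3r)$. By Arzelà–Ascoli it suffices to prove the following on each piece.

> There is $\varepsilon_0>0$ such that for every $\varepsilon_1>0$ and all small enough $\eta$, two $(\rho,\eta)$-symmetries for the same $(f,g)$ that are $\varepsilon_0$-close on $B'$ are $\varepsilon_1$-close on $B'$.

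A limit $\sigma$ of symmetries with $\eta\to0$ and convergent $(f,g,\rho)$ satisfies $\sigma^*\mu_g=\rho\mu_f$ on $B''$. Indeed, the difference of the continuous potentials has equal means on all small concentric circles of radii $s$ and $qs$, so it is harmonic.

If the claim fails, we therefore get $(f_k,g_k,\rho_k)\to(f,g,\rho)$ and exact symmetries $\sigma_k\ne\tilde\sigma_k$ on $B''$ with a common limit $\sigma$. This limit is nonconstant because $\mu_f(B')>0$. Choose a repelling periodic point $p\in B'$ of $f$ that is not critical for $\sigma$. Near $p$, the maps $\tau_k=\sigma_k^{-1}\tilde\sigma_k\ne\mathrm{id}$ preserve $\mu_{f_k}$ and tend to the identity.

We now use Levin's rescaling, with varying maps. Let $p_k$ be the continuation of $p$, with multiplier $\Lambda_k$. Take linearizing coordinates at $p_k$ that converge to one at $p$. The maps $\tau_{k,l}(t)=\Lambda_k^l\tau_k(\Lambda_k^{-l}t)$ also preserve $\mu_{f_k}$.

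Suppose $\tau_k(0)\ne0$ for infinitely many $k$. Fix a small $s>0$ and take $l_k$ maximal with $|\Lambda_k^{l_k}\tau_k(0)|\le s$. Then $l_k\to\infty$, and a subsequence of $\tau_{k,l_k}$ converges to a translation $t+\beta$ with $0<|\beta|\le s$ that preserves $\mu_f$. Letting $s\to0$ contradicts Levin's theorem.

So $\tau_k$ fixes $p_k$ for large $k$. For fixed large $k$, the maps $\tau_{k,l}$ converge to the linear part of $\tau_k$ as $l\to\infty$. By Levin's theorem for $f_k$, the map $\tau_k$ is linear. The argument of the previous paragraph shows that $\tau_k$ also fixes the continuation of a second repelling periodic point near $p$. Hence $\tau_k=\mathrm{id}$, a contradiction.

Since $d_1^{a_0}\le C\delta_1$, Proposition 5 gives the result. ∎

## 6. Maps of large height

**Proposition 7.** *There is $H_0=H_0(d)$ with the following property. Let $f$ be non-exceptional, $h(f)\ge h(g)$ and $H\ge H_0$. If $m(V)\le H(2D)^{-C}$, then $V$ has a relation of length at most $CL$ with $a'-a\le C$.*

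### Expanding places

Let $\mathsf g(x,y)=-\log[x,y]+\gamma(x)+\gamma(y)$ be the Green function of $f$. It has $\mu_f$-mean zero in each variable, and $\sum_{f(x')=x}\mathsf g(x',y)=\mathsf g(x,f(y))$ (see [BR, Ch. 10]). Factoring the Jacobian of $F_1$ gives
$$\log f^\#(x)=\chi-\sum_{w\in\operatorname{Crit}f}\mathsf g(x,w)+2\gamma(f(x))-2\gamma(x),\tag{6.1}$$
where $\chi=\chi_v\le C\lambda$ is the Lyapunov exponent.

Summing (6.1) over a non-superattracting cycle and over all places gives $\sum_v\chi_v=\sum_w\hat h_1(w)$. For non-Lattès $f$, this critical height is at least $c\,h(f)-C$, by Ingram's theorem [In] and [Si, Lemma 6.32]. So there is $\theta=\theta(d)>0$ such that, for large $H$, the places with
$$\chi\ge\theta\lambda>0$$
have weight at least $cH$. Call these places *expanding*.

Call $v$ *$N$-tame* if either $v\mid\infty$ and $\lambda\ge N$, or $v$ is finite and $|k|_v\ge q$ for all integers $1\le k\le N$. The places that are not $N$-tame have weight at most $N+\log N!$.

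Fix an expanding place, and put $S_j=\log(f^j)^\#$. Call $x$ *$R$-typical* if
$$|S_j(x)-j\chi|\le j\chi/10+R\lambda\quad\text{for all }j\ge0 .$$
Call a backward orbit $(x_j)_{j\ge0}$ *$R$-typical* if the numbers $S_j(x_j)$ satisfy the same inequalities. To choose a backward orbit at random, take $x_0$ with law $\mu_f$ and then take preimages uniformly.

**Lemma 8.** *For each $\varepsilon>0$ there is $R=R(d,\varepsilon)$ such that a random point, and a random backward orbit, is $R$-typical with probability at least $1-\varepsilon$. An $R$-typical point $x$ is classical, and for $s\ge0$,*
$$\mu_f(B(x,q^s))\ge e^{-C(s+R+1)}.\tag{6.2}$$

*Proof.* Lemma 1(a) gives $\|\mathsf g(\cdot,w)\|_{L^2(\mu_f)}\le C\lambda$ for every $w$. Hence
$$\int\mathsf g(x,w)\,\mathsf g(f^jx,w')\,d\mu_f=d_1^{-j}\int\mathsf g(x,f^jw)\,\mathsf g(x,w')\,d\mu_f=O(2^{-j}\lambda^2).$$
By (6.1), $\|S_j-j\chi\|_{L^2}^2\le Cj\lambda^2$. By Chebyshev's inequality, outside a set of probability $C/i_0$ we have $|S_{i^2}-i^2\chi|\le i^2\chi/20$ for all $i\ge i_0$. Since $\log f^\#\le C\lambda$, any other $S_j$ is bounded above and below by comparison with the neighbouring indices in $\{0\}\cup\{i^2:i\ge i_0\}$. The error is $C\lambda(i_0^2+\sqrt j)$. This proves the first claim for points, and the same proof applies to backward orbits.

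At a non-classical point, the spherical derivatives of all rational functions are bounded, by Cauchy's estimate. So typical points are classical. Finally, $(f^j)^\#(x)>q^{-C-s}$ for some $j\le C'(s+R+1)$. Lemma 1(b) then gives $d_1^j\mu_f(B(x,q^s))>1/2$. ∎

In particular, $\mu_f$ is carried by classical points at expanding places.

**Lemma 9.** *At each expanding $C$-tame place there is a disc $B=B(x_0,q^C)$, with $x_0$ a $C$-typical point, with the following property. For every $j$, at least $d_1^j/2$ inverse branches of $f^j$ are defined on $B$ and have image in a disc of radius $e^{-j\chi/2}$.*

*Proof.* By Lemma 8, for some constant $R$ there is an $R$-typical $x_0$ whose backward orbits are $R$-typical with probability at least $1/2$. Fix such an orbit. It satisfies $f^\#(x_j)\ge q^{2R}e^{-j\chi/5}$.

In standard coordinates, the $k$-th Taylor coefficient of $f$ is at most $q^{-Ck}$. So if $r\le q^Cf^\#(x)^2$, then $f$ has an inverse branch from $B(f(x),r)$ into $B(x,e^{\chi/10}r/f^\#(x))$. At archimedean places we use here that tameness gives $e^{\chi/10}\ge2$.

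Put $r_0=q^{5R+C'}$ and $r_j=r_0e^{j\chi/10-S_j(x_j)}$, so that $r_j\le r_0q^{-R}e^{-4j\chi/5}$. For large $C'$ we have $r_{j-1}\le q^Cf^\#(x_j)^2$ for all $j$. By induction, $f^j$ has an inverse branch $B(x_0,r_0)\to B(x_j,r_j)$. ∎

### Clustering

The last step of the next proof is a quantitative version of the disjoint-discs argument in [JY, §4].

**Lemma 10.** *There are $M=M(d)$ and discs $B'\subset B$ with $\mu_f(B')\ge c$ such that the following holds. For each $T$ there are $\eta$ and $N$, depending only on $(d,T)$, for which hypothesis (c) of Proposition 5 holds at every expanding $N$-tame place.*

*Proof.* Rescale a standard coordinate at $x_0$ by a factor of size $q^{-C}$, call it $t$, and put $U_k=\{|t|<q^k\}$. By (4.1) we can arrange that every symmetry satisfies $|\sigma|\le q^{-1}$ or $|1/\sigma|\le q^{-1}$ on $U_{-2}$. The two cases are alike, so we treat the first. The first and second divided differences of $\sigma$ are then at most $1$ on $U_0$. Take $B'=U_2$. By (6.2), $\mu_f(U_4)\ge c$.

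*Sample points.* Given $\beta>0$ and an integer $s\ge1$, there are $k$, $s'\ge s$ and $\beta'>0$, depending only on $(d,\beta,s)$, with the following property. Every Borel set $E\subset U_3$ with $\mu_f(E)\ge\beta$ contains points $t_1,\dots,t_k$ such that:

- **(S1)** If $F$ is analytic, $|F|\le q^{-2}$ on $U_0$, and $|F(t_i)|\le q^{s'}$ for all $i$, then $|F|\le q^s$ on $U_2$.
- **(S2)** The tent $\varphi_i$ centred at $t_i$ with outer radius $q^{s'+9}$ satisfies $\int\varphi_i\,d\mu_f\ge\beta'$.

To see this, take $k=s+3$, and take $R$ such that the $R$-typical points of $E$ have measure at least $\beta/2$. By Lemma 1(a), we can choose $k$ of them at mutual distance at least $q^u$, with $u=u(d,\beta,k)$. Newton's interpolation formula gives
$$\sup_{U_2}|F|\le q^{-1}\max\Big(q^{-uk}\max_i|F(t_i)|,\ q^k\sup_{U_0}|F|\Big).$$
So (S1) holds with $s'=s+uk+1$. Property (S2) follows from (6.2).

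In Steps 1 and 2, $\eta$ is small and $N$ is large in terms of $d$ only.

*Step 1: injectivity.* We have $\sigma^*\mu_g(U_3)\ge\rho\mu_f(U_4)-\eta\ge c$. By Lemma 1(a), $\sup_{U_2}|\sigma-\sigma(0)|\ge q^C$. Hence $\sup_{U_2}|\sigma'|>q^s$ for a constant $s$. At finite places this uses that a dominant Taylor term has index $j\le C$, and that $|j|_v\ge q$.

Sample $U_4$ with this $s$, and write $s_0=s'$. By (S1), $|\sigma'(t_i)|\ge q^{s_0}$ for some $i$. Divide the symmetries according to this $i$, and put
$$w=q^{s_0+3},\qquad W_k=\{|t-t_i|<q^kw\}.$$
On $W_0$, the difference quotients of $\sigma$ equal $\sigma'(t_i)$ up to relative error $q^2$. So $\sigma$ is injective there. By (S2), $\mu_f(W_4)\ge c$.

*Step 2: boundedly many classes.* Sample $W_4$ with $s=2s_0+15$, obtaining new $t_i,s',\beta'$. By (S2) and injectivity, the closed disc of radius $q^{s'+9}$ about $\sigma(t_i)$ has $\mu_g$-measure at least $\rho\beta'-\eta\ge c$. Only boundedly many such discs can be disjoint. So the symmetries fall into boundedly many classes, within which each $\sigma(t_i)$ varies by at most $q^{s'}$. This defines $M$, independently of $T$. By (S1), two maps in one class satisfy $|\sigma_1-\sigma_2|\le q^{2s_0+15}$ on $U_2$.

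*Step 3: the classes are tight.* For two such maps, $\tau=\sigma_1^{-1}\sigma_2$ is defined on $W_1$, and $|\tau-\mathrm{id}|\le q^{10}w$ there. So $\tau-\mathrm{id}$ is $q^8$-Lipschitz on $W_2$. By tameness, the iterates $\tau^j$ with $j\le N$ are defined, injective and $q^{-1}$-Lipschitz on $W_3$. Each increment $\tau^{j+1}(t)-\tau^j(t)$ equals $\tau(t)-t$ up to relative error $q^6$. Using tameness again,
$$|\tau^j(t)-\tau^l(t)|\ge q\,|\tau(t)-t|\qquad(0\le l<j\le N).$$

Sample $W_4$ once more, with $s\ge\max(T,2s_0+15)$. Suppose $|\tau(t_i)-t_i|>q^{s'}$ for some $i$. Then the tents $\varphi_i\circ\tau^{-j}$, for $0\le j<N$, have disjoint supports. Since $\sigma_2=\sigma_1\tau$,
$$\int\varphi_i\circ\tau^{-j-1}\,d\sigma_1^*\mu_g=\int\varphi_i\circ\tau^{-j}\,d\sigma_2^*\mu_g .$$
So the $\mu_f$-integrals of consecutive tents differ by at most $8d\eta$. This gives $1\ge N(\beta'-8dN\eta)$, which is false if $N>2/\beta'$ and $\eta$ is small.

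Hence $|\sigma_1(t_i)-\sigma_2(t_i)|\le q^{s'}$ for all $i$. By (S1), $|\sigma_1-\sigma_2|\le q^T$ on $B'$. ∎

*Proof of Proposition 7.* By Lemma 4, the expanding places with $\int\ell_v\,d\nu_v\le C\lambda L$ have weight at least $cH$. Consider such a place that is also $C$-tame.

The points of $X$ lying over the images of the branches of $f^a$ from Lemma 9 have $\nu_v$-measure at least $\mu_f(B)/2$. Since $\mu_f(B)\ge c$, those among them with $\ell_v\le C'\lambda L$ have measure at least $\mu_f(B)/4$. Let $a\ge a_0=\lceil C''L\rceil$. At each such classical point $z$, the disc of Lemma 4 contains the whole image of the branch of $f^a$. So $z$ lies on an inverse branch of $\phi_a$ over $B$. Each of these has $\nu_v$-measure $\mu_f(B)/e_a$, so there are at least $e_a/4$ of them.

Thus (a) and (b) hold with some small $\kappa=\kappa(d)$. Now choose, in this order: $M$ from Lemma 10, $T$ from Proposition 5, and $\eta,N$ from Lemma 10. Finally choose $H_0$ so large that discarding the places that are not $N$-tame leaves weight at least $\kappa H$. Proposition 5 applies, with $d_1^{a_0}\le(2D)^C$. ∎

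## 7. Exceptional maps

We recall some facts from [Mi]. For exceptional $f$, the map $\varpi:G\to\mathbb P^1$ is the quotient by a group of automorphisms of order dividing $12$, and it omits at most two points. A point $\varpi(u)$ is preperiodic exactly when $u$ is torsion. The height $\hat h_f\circ\varpi$ is comparable to the canonical height of $G$.

Put $h(G)=1$ for $\mathbb G_m$, and $h(G)=\max(1,h(j))$ for an elliptic curve with invariant $j$. Then $h(f)\le Ch(G)$, because apart from finitely many conjugacy classes, $f$ lies in one of finitely many algebraic families over the Legendre line.

The twelfth power of the invariant form descends to a differential $\Omega_f=\omega_f(x)\,dx^{12}$ with $\deg\omega_f\le24$, and $f^*\Omega_f$ is proportional to $\Omega_f$.

Conversely, suppose $g^*\Omega$ is proportional to $\Omega$ for a nonzero rational $k$-differential $\Omega$. Then $e(y)=1+\operatorname{ord}_y\Omega/k$ satisfies $e(y)=\deg_y(g)\,e(g(y))$, and $e(y)=1$ for almost all $y$. So $1/e(y)$ is a positive integer if $y$ has infinite backward orbit, and $e(y)=0$ otherwise. Thus $g$ is a self-covering of the orbifold with weights $1/e$, and it is exceptional [Mi, §4]. The function $R=\Omega^{12}/\Omega_g^k$ is proportional to $R\circ g$, so it is constant.

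A hypersurface in $\prod G_i$ whose tangent hyperplane is constant has a stabilizer of codimension one. So for exceptional $f_1,\dots,f_n$ and essential $V=\{P=0\}$,
$$V\text{ is a coset}\iff\text{the functions }(\partial_iP)^{12}/\omega_{f_i}(x_i)\text{ have constant ratios on }V.\tag{7.1}$$

**Lemma 11.** *Let $Z\subset G^2$ be an irreducible curve that is not a translate of a subgroup, with projections of degree at most $D$, where $D\ge2$. If $Z$ has infinitely many points of height at most $\varepsilon$, then $\varepsilon\ge h(G)D^{-C}$.*

For $\mathbb G_m$ this is contained in [DP1] and [AD]. For elliptic curves, bounds of this kind are due to David and Philippon [DP2]. We give a short proof, based on the difference map of Ullmo and Zhang and on Gubler's tropical method [Gu].

*Proof for $G=E$.* Let $\overline{\mathcal L}$ be the canonical adelic bundle of degree one on $E$, with measures $\mu$. At finite places put $\ell=\log^+|j|_v$. At infinite places put $\ell=2\pi\operatorname{Im}\tau_v$, with $\tau_v$ in the standard fundamental domain. Then $\sum_v\ell\ge c\,h(E)$.

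Let $\tilde Z$ be the normalization of $Z$, with projections $p_1,p_2$. Since $Z^2\le2D^2$, the genus of $\tilde Z$ lies between $2$ and $D^2+1$, and the stabilizer of $Z$ has order at most $2D^2$. Fix a prime $r\in[200D^5,400D^5]$. Consider the following triples $(Y,p,p')$, at most $D^C$ in number:

- $Y=\tilde Z$, $p=p_1$ and $p'=kp_1+lp_2$, where $0<\max(|k|,|l|)\le D$.
- $Y$ is a normalized component of $\{(z,z'):p_1(z')=p_1(z)+\xi\}$ with $\xi$ of order $r$, and $p=p_1(z)$, $p'=p_2(z')-p_2(z)$.

In all cases $p$ and $p'$ are nonconstant, and $\deg p\le D^2$. Zhang's inequality [Zh] gives $p_1^*\overline{\mathcal L}\cdot p_2^*\overline{\mathcal L}\le CD\varepsilon$. By the parallelogram law and nefness, $p^*\overline{\mathcal L}\cdot p'^*\overline{\mathcal L}\le D^C\varepsilon$. So $\overline{\mathcal M}=p^*\overline{\mathcal L}/\deg p-p'^*\overline{\mathcal L}/\deg p'$ satisfies $-\overline{\mathcal M}^2\le D^C\varepsilon$.

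It suffices to find, at each place with $\ell>0$, a triple and a function $\varphi$ with
$$\mathcal E(\varphi)\le\ell D^C,\qquad\int\varphi\,c_1(\overline{\mathcal M})\ge\ell D^{-C}.$$
Indeed, one triple then serves a set of places with $\sum\ell\ge h(E)D^{-C}$, and (2.4) concludes.

*Finite places.* Here $E$ is a Tate curve, and $\mu$ is the uniform measure on a circle of length $\ell$. The stable skeleton of $\tilde Z$ has at most $3D^2$ edges. On an edge $e$, a map $p:\tilde Z\to E$ has an integer slope $s_e(p)$. This slope is additive in $p$, and $|s_e(p)|\le\deg p$. The measure $p^*\mu$ is carried by the edges, with density $s_e(p)^2/\ell$.

Choose $e$ with $p_1^*\mu(e)\ge1/(3D^2)$. Its length lies between $\ell/(3D^4)$ and $\ell D$. Take $p'=s_e(p_2)p_1-s_e(p_1)p_2$, which has slope zero on $e$. Let $\varphi$ be the distance to the ends of $e$ on $e$, and zero on the rest of the skeleton.

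*Infinite places.* Write $E=\mathbb C/2\pi i(\mathbb Z+\tau_v\mathbb Z)$, with coordinate $u$, and put $w=\ell/(20D^2)$. There is a band $|\operatorname{Re}u-u_0|<5w$ free of critical values of $p_1$. Take a component of its preimage, and let $A_k$ be the part where $|\operatorname{Re}u-u_0|<kw$.

Let $\xi=2\pi i\tau_v/r$, so that $|\xi|\le2\ell/r$. The map $u\mapsto(u,u+\xi)$ embeds $A_3$ in one of the curves $Y$. The function $F=dp_2/du$ satisfies $\int_{A_5}|F|^2p_1^*\mu\le D$. Cauchy's formula and Minkowski's inequality give
$$p'^*\mu(A_2)=\int_{A_2}|F(u+\xi)-F(u)|^2\,p_1^*\mu\le D|\xi|^2/w^2\le D^{-5}/25 .$$
Take $\varphi=\max(0,2w-|\operatorname{Re}u-u_0|)$ on $A_3$. Then $\mathcal E(\varphi)\le4wD$ and $\int\varphi\,p^*\mu\ge w/(5D^2)$. Hence $\int\varphi\,c_1(\overline{\mathcal M})\ge w/(10D^4)$. ∎

**Proposition 12.** *Let $f$ be exceptional and $h(f)\ge h(g)$. If $m(V)\le H(2D)^{-C}$, then $g$ is exceptional and $V$ is a coset.*

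*Proof.* The divisor $W=V+(\mathrm{id},g)^*V$ has $m(W)=2m(V)$. By Lemma 2, for infinitely many $y$, all points $(x,y)\in W$ satisfy $\hat h_1(x)\le3H(2D)^{-C}$.

Let $x(y)$ and $x'(y)$ be two local branches of $W$. The algebraic curve traced by $(x(y),x'(y))$ has degree $O(D^2)$ and infinitely many points of such small height. Since $H=O(h(G))$, Lemma 11 shows that it lifts to a translate of a subgroup of $G^2$, provided $C$ is large. So $x^*\Omega_f$ and $x'^*\Omega_f$ have constant ratio.

Take for $x$ a branch of $V$. Monodromy multiplies $x^*\Omega_f$ by roots of unity, so some power $\Omega$ of it is a rational differential in $y$. Taking for $x'$ a branch of $x\circ g$ shows that $g^*\Omega$ is proportional to $\Omega$. Hence $g$ is exceptional and $x^*\Omega_f/\Omega_g$ is constant. Now apply (7.1). ∎

## 8. Proofs of the theorems

If $V$ has a relation and $(x,y)\in V$, then $x$ is preperiodic if and only if $y$ is. Indeed, $(f^a,g^b)(V)$ is invariant under $(f^{a'-a},g^{b'-b})$ and has finite fibres.

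**Proposition 13.** *Let $V$ be essential over $\overline{\mathbb Q}$, with $\delta_i\le D$. Then one of the following holds:*

(i) *$n=2$ and $V$ has a relation of length at most $CL$;*

(ii) *$V$ is a coset;*

(iii) *$m(V)\ge H(2D)^{-C}$.*

*Proof.* Arrange that $h(f_1)$ is maximal. For $n=2$, combine Propositions 6, 7 and 12.

Let $n\ge3$, and suppose that (iii) fails for a large $C$. Fix $j\ge2$. By repeated use of Lemma 2, a Zariski dense set of the slices of $V$ in the variables $(x_1,x_j)$ satisfy $m\le2H(2D)^{-C}$. A general slice has only essential components, because $P$ is irreducible and involves both variables. So each component satisfies (i) or (ii).

Only finitely many curves of partial degrees at most $D$ satisfy (i). Indeed, they form a constructible set. This set is countable over $\mathbb C$, since each such curve is determined by finitely many of its preperiodic points. If (i) occurred on a dense set of slices, one fixed curve would lie in a dense set of slices. Then $P$ would involve only $x_1$ and $x_j$, which is false.

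So $f_1$ and $f_j$ are exceptional, and a dense set of slices are unions of cosets. The corresponding subgroups of $G_1\times G_j$ have bounded degree, so there are finitely many of them. Let $\tilde V$ be a component of the lift of $V$ to $\prod G_i$. For one such subgroup $B_j$, we have $z+B_j\subset\tilde V$ for a dense set of $z\in\tilde V$. So $B_j$ stabilizes $\tilde V$. Each $B_j$ surjects onto $G_j$, so $B_2+\dots+B_n$ has dimension $n-1$. Thus $V$ is a coset. ∎

**Proof of Theorem B.** The first claim of part 1 is Proposition 13. In case (iii), apply (3.1) with $T$ a sufficiently large power of $2D$, to the affine points of $V$ of height at most $H(2D)^{-A}$. For large $A$, its conclusion contradicts (iii). So some polynomial of partial degrees less than $T^2D$, not divisible by $P$, vanishes at all these points. Adding the divisors at infinity proves the second claim.

For part 2, let $f_1$ be non-exceptional. For $n=2$ use Proposition 6. For $n\ge3$ and small $m(V)$, Proposition 6 gives relations of bounded length on a dense set of slices. We have just seen that this is impossible. ∎

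**Proof of Theorem A.** Over $\overline{\mathbb Q}$, we have shown that an essential hypersurface satisfies (i), (ii), or

(iii′) its preperiodic points lie in a divisor of partial degrees at most $(2D)^C$ that does not contain it.

This also holds over $\mathbb C$. Fix the degrees, and restrict (iii′) to points whose orbit has at most $k$ elements. The trichotomy is then a first-order statement about algebraically closed fields; for (ii) this follows from (7.1) and the discussion before it. So it transfers to $\mathbb C$. As $k\to\infty$, the finite-dimensional spaces of forms vanishing on these points stabilize, which gives (iii′).

Now let $V$ be irreducible of degree $D$ and dimension $r$. We use induction on $r$, and may assume that $0<r<n$ and that $x_1,\dots,x_r$ are algebraically independent on $V$. For $j>r$, let $P_j(x_1,\dots,x_r,x_j)$ be the irreducible equation that holds on $V$. Its partial degrees are at most $D$. In the variables it involves, it defines a point or an essential hypersurface $V_j$.

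Suppose that every $V_j$ is a preperiodic point, a curve with a relation, or a coset containing the image of a torsion point. Then, on a dense open subset of $V$, if $x_1,\dots,x_r$ are preperiodic, so are all the $x_j$. So preperiodic points are dense in $V$, and the bound is trivial.

Otherwise, some $V_j$ is a non-preperiodic point, or a coset without torsion points, or satisfies (iii′). In the first case $V$ has no preperiodic points. In the second, each preperiodic point of $V_j$ has a coordinate omitted by some $\varpi_i$. In every case, Bézout's theorem puts $V\cap\operatorname{Prep}(\Phi)$ in a proper closed subset of $V$ of degree at most $(2D)^C$. Apply the induction hypothesis to its components. ∎

**Proof of Theorem C.** Assume that $f$ is non-exceptional, and put $D=\max(\delta_1,\delta_2)$. First let everything be defined over $\overline{\mathbb Q}$ with $h(\Phi)\le h_0$, and let constants depend on $h_0$.

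If $V$ has no relation of length at most $CL$, then $m(V)\ge c$ by Proposition 6. Suppose $V$ has more than $2T^2\delta_1\delta_2$ affine preperiodic points. By Bézout's theorem they satisfy the hypothesis of (3.1), so $c\le CT^{-1}\log TD$. This forces $T\le CL$. Hence $V$ has at most $C\delta_1\delta_2L^2$ preperiodic points.

For complex $(f,g)$, let $\Lambda$ be its Zariski closure over $\overline{\mathbb Q}$ in the affine variety of pairs of maps. Take a Noether normalization of $\Lambda$. The preimages of the points whose coordinates are roots of unity are dense in $\Lambda$, and their heights are bounded by some $h_0=h_0(f,g)$. Those with non-exceptional first map are still dense.

Fix $\delta_1,\delta_2,k$, and consider this property of a pair: every essential curve of these degrees has a relation of length at most $CL$, or has at most $C\delta_1\delta_2L^2$ points with orbit of size at most $k$. The property is constructible over $\overline{\mathbb Q}$ and holds on a dense subset of $\Lambda$. So it holds at the generic point $(f,g)$. Let $k\to\infty$. ∎

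**Proof of Theorem D.** For each degree and period of the curve, the assertion is first-order, so we may work over $\overline{\mathbb Q}$. A periodic essential curve $V$ forces $d_1=d_2$ and has infinitely many preperiodic points. Letting $T\to\infty$ in (3.1) gives $m(V)=0$.

Arrange that $h(f)\ge h(g)$. By Proposition 12, $f$ is non-exceptional. Propositions 6 and 7 give a relation with $s=a'-a\le C(d)$, and comparing degrees gives $b'-b=s$. Applying $(f^b,g^a)$ to the relation yields $\Phi^{a+b}(V)=\Phi^{a+b+s}(V)$. Since $V$ is periodic, $\Phi^s(V)=V$. ∎
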